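\documentclass[reqno]{amsart}
\usepackage{amsfonts, amsmath, amsthm, amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ch}{\overline{\mathfrak{a}_+}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Positive product formulas for all Weyl groups]
{A positive product formula for Bessel functions of all Weyl groups at small multiplicity}
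\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Bessel functions of Dunkl theory have been conjectured to satisfy a product formula with probability measures. We prove this for every crystallographic root system $R$ and every constant multiplicity $0<k<1/|R|$. The supports of the measures are the Horn polytopes of the corresponding compact Lie group, and the closed Weyl chamber becomes a commutative hypergroup. The proof rests on an exact formula for the integral of three Bessel functions, whose coefficients are intersection Poincar\'e polynomials of moduli spaces of flags, evaluated at $e^{i\pi k}$. By analytic continuation, the Horn polytope contains the support of the product distribution for every constant $k>0$. In type $A$, we obtain a positive convolution theorem for Macdonald's Laplace transform in the above range of $k$.
\end{abstract}

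\maketitle

\section{Introduction}

On a symmetric cone, the Laplace transform turns the convolution of positive measures into a product. For radial measures the transform involves only eigenvalues, and its kernel is a Bessel function of type $A_{n-1}$ whose multiplicity $k$ is half the Peirce constant, see \cite{FK94}. Macdonald \cite{M13} proposed to admit every $k>0$. His transform was made rigorous by R\"osler \cite{R20}, and Brennecken and R\"osler \cite{BR22} showed that the classical identities for spherical functions and hypergeometric series remain true. The convolution is harder to obtain, because for general $k$ there are no matrices which could be added. Its existence depends on a question that makes sense for every root system.

Let $R$ be a root system in a Euclidean space $\fa$, with reflection group $W$, open chamber $\fa_+$, multiplicity $k\geq 0$ and Bessel function $J=J_k$. The question is whether for $x,y\in\ch$ there is a probability measure $\mu_{x,y}$ on $\ch$ with
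\begin{equation}\label{product}
J(x,\xi)J(y,\xi)=\int_{\ch}J(z,\xi)\,d\mu_{x,y}(z)\qquad(\xi\in\fa_\C).
\end{equation}
It has been conjectured that this is so, and that these measures define a hypergroup; see \cite{R03} and \cite[Section 3]{RV08}. Formula \eqref{product} is classical in rank one and for the multiplicities which come from symmetric spaces. It is also known for $k=1$ and all reflection groups \cite{BBO09}, and for three series of type $B$ in which one of the two multiplicities is $\frac12$, $1$ or $2$ \cite{R07}. A version in which one factor is averaged over a sphere holds in general \cite{R03}. In type $A$, the conjecture says that the addition of random matrices makes sense at inverse temperature $\beta=2k$. It appears in this form in \cite{GM20}, and it would follow from Stanley's conjecture \cite[Conjecture 8.3]{St89} on products of Jack polynomials, for which we refer to \cite{Mi26}. The positive integral representations recently obtained in \cite{MS26} concern a single hypergeometric function and do not give \eqref{product}. We know of no earlier result that covers an interval of multiplicities for $D_n$ $(n\geq4)$, $E_6$, $E_7$, $E_8$ or $F_4$.

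\smallskip
In this paper we prove the conjecture on such an interval, for all Weyl groups at once. Let $H(x,y)\subseteq\ch$ be the Horn polytope, that is, the set of spectra of sums $X+Y$, where $X$ and $Y$ are elements of the compact Lie algebra of type $R$ with spectra $x$ and $y$. Put $\omega(x)=\prod_{\alpha\in R_+}|\langle\alpha,x\rangle|^{2k}$.

\begin{theorem}\label{main}
Let $R$ be crystallographic, and let $k$ be a constant multiplicity with $0<k<1/|R|$. For all $x,y\in\ch$ there is a unique compactly supported probability measure $\mu_{x,y}$ which satisfies \eqref{product}, and
$$\supp\mu_{x,y}=H(x,y).$$
With the convolution $\delta_x*\delta_y:=\mu_{x,y}$, the chamber $\ch$ is a commutative hypergroup with Haar measure $\omega(x)dx$.
\end{theorem}

For arbitrary $k>0$, formula \eqref{product} holds with a distribution $\mu_{x,y}$. We deduce in Corollary \ref{support} that this distribution is supported in $H(x,y)$ for every constant $k>0$. The positivity conjecture in its full generality is not settled here: we do not treat larger $k$, unequal multiplicities or non-crystallographic groups.

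Up to a positive factor, the density of $\mu_{x,y}$ is an oscillatory integral of three Bessel functions. Theorem \ref{formula} converts it into a sum of non-negative terms. For generic $a_1,a_2,a_3\in\fa_+$ and $r=\dim\fa$, it states that
\begin{equation}\label{intro_formula}
\int_\fa\prod_{p=1}^3J(a_p,i\xi)\,\omega(\xi)d\xi
=|W|\,(2\sin\pi k)^r\!\sum_{\bw\in W^3}\chi_\bw(e^{i\pi k})\int_{\fa_+}\prod_{p=1}^3Z_{w_p}(a_p,\xi)\,\omega(\xi)d\xi .
\end{equation}
The functions $Z_w$ are the Kazhdan--Lusztig coordinates of a Bessel function with values in the Hecke algebra, and they are non-negative by a maximum principle. The Laurent polynomial $\chi_\bw$ records the intersection cohomology of a moduli space of stable triples of flags. Its value at $e^{i\pi k}$ is non-negative by the hard Lefschetz theorem.

Several ingredients have their origin elsewhere. The Hecke algebra monodromy of the Bessel system is taken from Opdam \cite{O93}. The asymptotic argument in Lemma \ref{Jost} follows R\"osler and de Jeu \cite{RdJ02}; see \cite{La26} for related uniform bounds. Our maximum principle is of the type introduced by Weinberger \cite{We75}. The count of stable points by an alternating sum over a building is known from vector bundles and period domains \cite{LR96, DOR10}, and the use of buildings for Horn's problem is due to Kapovich, Leeb and Millson \cite{KLM09}.

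\smallskip
Section 2 collects the background. In Section 3 we construct the Bessel function with values in the Hecke algebra, and in Section 4 we prove that its coordinates are non-negative. Section 5 deals with stable triples of flags, and Section 6 with formula \eqref{intro_formula}. Theorem \ref{main} and its consequences, including the one for Macdonald's transform, are proved in Section 7.

\smallskip
Unless stated otherwise, $k$ is fixed with $0<k<1/|R|$ and is omitted from the notation. The letter $C$ denotes constants which may change from line to line.

\section{The Dunkl setting, Horn polytopes and the Hecke algebra}

Let $R$ be a reduced crystallographic root system which spans $\fa$. We put $N=|R_+|$, so that our standing assumption is $0<2kN<1$. We write $\alpha(\xi)=\langle\alpha,\xi\rangle$, extended bilinearly to $\fa_\C$. The simple roots are $\alpha_1,\dots,\alpha_r$, with reflections $s_1,\dots,s_r$ and dual basis $\varpi_1,\dots,\varpi_r$. The length function on $W$ is $\ell$, the longest element is $w_0$, and $\bar x:=-w_0x$. For $I\subseteq\{1,\dots,r\}$, the group generated by the $s_j$ with $j\in I$ is $W_I$, and its longest element is $w_I$. Functions on $\ch$ are identified with $W$-invariant functions on $\fa$.

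We use the following facts from \cite{dJ93, O93, RV08}. The Dunkl kernel $E(a,\cdot)$ is the only function $f$, holomorphic near $0$ with $f(0)=1$, for which
\begin{equation}\label{Dunkl}
\partial_\eta f(\xi)+k\sum_{\alpha\in R_+}\frac{\alpha(\eta)}{\alpha(\xi)}\bigl(f(\xi)-f(s_\alpha\xi)\bigr)=\langle a,\eta\rangle f(\xi)\qquad(\eta\in\fa).
\end{equation}
It is entire, and $J(a,\xi)=|W|^{-1}\sum_{g\in W}E(ga,\xi)$. For $x,\xi\in\fa$ one has $J(x,\xi)>0$, $|J(x,i\xi)|\leq1$ and $J(x,-i\xi)=J(\bar x,i\xi)$. The Dunkl transform
$$\widehat f(\xi)=\int_\fa f(x)J(x,-i\xi)\,\omega(x)dx$$
is a bijection of the space of $W$-invariant Schwartz functions. With $c=\int_\fa e^{-|x|^2/2}\omega(x)dx$, the map $f\mapsto c^{-1}\widehat f$ is an isometry for the norm of $L^2(\omega)$, and $f(x)=c^{-2}\int_\fa\widehat f(\xi)J(x,i\xi)\omega(\xi)d\xi$. For any $k>0$ and $x,y\in\ch$ we define a tempered distribution on invariant test functions by
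\begin{equation}\label{mu}
\mu_{x,y}(f):=c^{-2}\int_\fa\widehat f(\xi)\,J(x,i\xi)J(y,i\xi)\,\omega(\xi)d\xi .
\end{equation}
It depends continuously on $(x,y)$, and it is the only possible candidate in \eqref{product}.

Let $G$ be the complex adjoint group with root system $R$. We identify $\fa$ with a Cartan subalgebra of a compact real form of its Lie algebra. The adjoint orbit of an element $X$ of this real form meets $\ch$ in a single point $\sigma(X)$, its spectrum. Then
$$H(x,y)=\{\sigma(X+Y):\ \sigma(X)=x,\ \sigma(Y)=y\}.$$
The map $\sigma$ is $1$-Lipschitz. Hence $H(x,y)$ is continuous in $(x,y)$ for the Hausdorff metric, and $|z-x|\leq|y|$ for $z\in H(x,y)$. The set
$$\Gamma=\{(a_1,a_2,a_3)\in\ch^{\,3}:\ \bar a_3\in H(a_1,a_2)\}$$
is a closed convex cone with non-empty interior, see \cite{BS00, Ku14}.

The Hecke algebra has a basis $(T_w)_{w\in W}$ over $\mathbb Z[v,v^{-1}]$. With $q=v^2$, its multiplication is given by
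\begin{equation}\label{Hecke}
T_{s_j}T_w=\begin{cases}T_{s_jw}&\text{if }s_jw>w,\\ (q-1)T_w+qT_{s_jw}&\text{if }s_jw<w.\end{cases}
\end{equation}
Let $\varepsilon$ be the character $T_w\mapsto q^{\ell(w)}$, and let
$$b_w=v^{-\ell(w)}\sum_{w'\leq w}P_{w',w}(q)\,T_{w'}$$
be the Kazhdan--Lusztig basis \cite{KL79}. The structure constants of this basis, and the $\varepsilon(b_w)$, are Laurent polynomials in $v$ with non-negative coefficients which are invariant under $v\mapsto v^{-1}$ and have degree at most $N$. Moreover $\varepsilon(b_w)\neq0$. See \cite{KL80, Lu85}.

We denote by $\HH$ the complex algebra obtained by setting
$$v=e^{i\pi k},\qquad q=e^{2\pi ik}.$$
Since $\cos(\pi km)>0$ for $|m|\leq N$, the structure constants become non-negative real numbers, and $\varepsilon(b_w)>0$. We put $e_I=b_{w_I}/\varepsilon(b_{w_I})$, which is a multiple of $\sum_{w\in W_I}T_w$. Thus $e_IT_{s_j}=qe_I$ for $j\in I$, and $e_Ih=h$ whenever $T_{s_j}h=qh$ for all $j\in I$.

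\begin{lemma}\label{gauge}
For $h=\sum_wh_wb_w\in\HH$ put $\nu(h)=\sum_w\varepsilon(b_w)\,(|h_w|-\Re h_w)$. The function $\nu$ is non-negative and sublinear over $\R$, and it vanishes exactly when all $h_w\geq0$. Moreover, $\nu(e_Ih)\leq\nu(h)$ for all $I$.
\end{lemma}

\begin{proof}
The function $z\mapsto|z|-\Re z$ is sublinear on $\C$ with zero set $[0,\infty)$, which gives the first assertions. Write $e_Ib_w=\sum_{w'}m_{w'w}b_{w'}$. Then $m_{w'w}\geq0$, and $\sum_{w'}m_{w'w}\varepsilon(b_{w'})=\varepsilon(b_w)$ because $\varepsilon(e_I)=1$. The inequality now follows from sublinearity.
\end{proof}

\section{A Bessel function with values in the Hecke algebra}

Fix $a\in\fa_+$. On $\C^W$ consider the diagonal matrices $\Lambda(\xi)$ with entries $\langle ga,\xi\rangle$, $g\in W$, and the permutation matrices $(S_\alpha F)_g=F_{s_\alpha g}$. By \eqref{Dunkl}, the vector $F=(E(ga,\cdot))_{g\in W}$ solves the Knizhnik--Zamolodchikov system
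\begin{equation}\label{KZ}
\partial_\eta F=\Lambda(\eta)F-k\sum_{\alpha\in R_+}\frac{\alpha(\eta)}{\alpha(\xi)}(1-S_\alpha)F\qquad(\eta\in\fa).
\end{equation}
This system is integrable on the complement of the complex walls $\alpha(\xi)=0$, see \cite{O93}. If $F$ is a local solution and $w\in W$, then so is $w^*F$, where $(w^*F)_g(\xi)=F_{wg}(w\xi)$. Let $[F]$ denote the mean of the components of $F$. Then $[w^*F](\xi)=[F](w\xi)$, and \eqref{KZ} gives
\begin{equation}\label{scalar}
\partial_\eta[F]=[\Lambda(\eta)F],\qquad L[F]=|a|^2[F],\qquad\text{where }\ L=\Delta+2k\sum_{\alpha\in R_+}\frac{\partial_\alpha}{\alpha(\xi)} .
\end{equation}

Let $\TT=\fa+i\fa_+$, and let $\TT'$ be the set of points of $\overline\TT$ which lie on no complex wall. The set $\TT'$ is contractible and contains all open real chambers. From now on, a \emph{solution} is a solution of \eqref{KZ} on $\TT'$. Powers of $\Pi(\xi)=\prod_{\alpha\in R_+}\alpha(\xi)$ are defined on $\overline\TT$ by $0\leq\arg\alpha(\xi)\leq\pi$.

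\begin{lemma}\label{Jost}
There is a fundamental matrix of solutions of the form $Y(\xi)=\Pi(\xi)^{-k}A(\xi)e^{\Lambda(\xi)}$ with
\begin{equation}\label{Abound}
\|A(\xi)^{\pm1}\|\leq C\prod_{\alpha\in R_+}\bigl(1+|\alpha(\xi)|^{-1}\bigr)^k\qquad(\xi\in\TT').
\end{equation}
It is continuous in $a$, and $C$ is locally bounded in $a$.
\end{lemma}

\begin{proof}
Let $U(\xi',\xi)$ be the propagator of the system satisfied by $\Pi^kF$. This system arises from \eqref{KZ} if $1-S_\alpha$ is replaced by $-S_\alpha$. Fix $\eta\in\fa_+$ and put $\xi_t=\xi+it\eta$ for $t\geq0$. Since $\Im\alpha(\xi)\geq0$, we have
\begin{equation}\label{rootbound}
|\alpha(\xi_t)|^2\geq|\alpha(\xi)|^2+t^2\alpha(\eta)^2 .
\end{equation}
The matrix $V(t)=e^{-it\Lambda(\eta)}U(\xi_t,\xi)$ satisfies $V'=BV$ with
$$B(t)=k\sum_{\alpha\in R_+}\frac{i\alpha(\eta)}{\alpha(\xi_t)}\,e^{-it\Lambda(\eta)}S_\alpha e^{it\Lambda(\eta)} .$$
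Each non-zero entry of $B$ is the product of an oscillating factor and a function which is $\mathcal O(t^{-1})$ with derivative $\mathcal O(t^{-2})$. The frequencies are $\langle ga-s_\alpha ga,\eta\rangle$, and they are non-zero because $a$ and $\eta$ are regular. Integration by parts shows that $Q(t)=\int_t^\infty B$ exists and is $\mathcal O(t^{-1})$, uniformly in $\xi$. Now
$$\bigl((1+Q)V\bigr)'=QBV,\qquad QB=\mathcal O(t^{-2}).$$
Hence $V(t)$ has an invertible limit $V(\infty)$, and $V(\infty)V(1)^{-1}$ and its inverse are bounded uniformly in $\xi$. By \eqref{rootbound},
$$\int_0^1\|B(t)\|dt\leq k\sum_{\alpha\in R_+}\log\bigl(1+2\alpha(\eta)/|\alpha(\xi)|\bigr).$$
Gronwall's inequality therefore gives \eqref{Abound} for
$$A(\xi):=V(\infty)^{-1}=\lim_{t\to\infty}U(\xi,\xi_t)e^{it\Lambda(\eta)}.$$
For fixed $\xi,\xi'$ we have $U(\xi'_t,\xi_t)\to e^{\Lambda(\xi'-\xi)}$, while $U(\xi',\xi'_t)$ stays bounded. Thus $U(\xi',\xi)A(\xi)=A(\xi')e^{\Lambda(\xi'-\xi)}$, which says that $Y$ solves \eqref{KZ}. All estimates are locally uniform in $a$.
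\end{proof}

Let $Y^w$, $w\in W$, be the columns of $Y$. For a solution $F$, let $M_jF$ be the solution which agrees with $s_j^*F$ on $\fa_+$.

\begin{lemma}\label{monodromy}
\begin{enumerate}
\item[\rm(1)] $(M_j-1)(M_j+q^{-1})=0$.
\item[\rm(2)] If $g=s_{j_1}\cdots s_{j_l}$ is reduced, then $g^*F=M_{j_l}\cdots M_{j_1}F$ on $\fa_+$.
\item[\rm(3)] Let $\xi_0\in\ch$ have stabilizer $W_I$, and let $M_jF=F$ for all $j\in I$. Then $F|_{\fa_+}$ extends holomorphically to a neighborhood of $\xi_0$, where $w^*F=F$ for all $w\in W_I$.
\item[\rm(4)] If $s_jw>w$, then $M_jY^w$ is a non-zero multiple of $Y^{s_jw}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The residue of \eqref{KZ} along the wall $\alpha_j=0$ has the eigenvalues $0$ and $-2k$, which do not differ by an integer. Near a generic point $\xi_0$ of this wall, every solution is therefore a sum of solutions $F_0$ and $\alpha_j^{-2k}F_1$ with holomorphic $F_0,F_1$. These are determined by their values at $\xi_0$, which lie in the $(+1)$- and the $(-1)$-eigenspace of $S_{\alpha_j}$, respectively. It follows that $s_j^*F_0=F_0$ and $s_j^*F_1=-F_1$. On the way from $\fa_+$ to $s_j\fa_+$ in $\TT'$, the argument of $\alpha_j$ increases by $\pi$. So $M_j$ acts on the two summands by $1$ and by $-q^{-1}$.

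(2) Let $g=g's_j>g'$, so that $\beta=g'\alpha_j$ is positive. A small half-turn about the wall $\alpha_j=0$ with $\Im\alpha_j>0$ is mapped by $g'$ to a small half-turn from $g'\fa_+$ to $g\fa_+$ with $\Im\beta>0$. The latter is homotopic, off the walls, to a path in $\TT'$. The claim follows by induction on $\ell(g)$.

(3) Take a small ball about $\xi_0$, remove the walls and divide by $W_I$. The fundamental group of this space is generated by the half-turns about the walls $\alpha_j=0$, $j\in I$, see \cite{Br71}. So $F$ is single-valued and $W_I$-equivariant on the ball minus the walls. By the local description in (1), a single-valued solution is holomorphic at the generic points of each wall. The remaining set has codimension two and is removable.

(4) Fix a point $\eta_0\in\ch$ whose stabilizer is $\{1,s_j\}$, and consider the set
$$\Omega=\{x+i\eta_0:\ x\in\fa,\ \alpha_j(x)\geq1\}.$$
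It can be reached from $\fa_+$ by paths along which both $\xi$ and $s_j\xi$ stay in $\TT'$. Hence $M_jY^w=s_j^*Y^w$ on $\Omega$. All roots are bounded away from $0$ on $\Omega$ and on $s_j\Omega$. Write $M_jY^w=\sum_{w'}c_{w'}Y^{w'}$. Using \eqref{Abound} for $A^{-1}$ at $\xi=x+i\eta_0$ and for $A$ at $s_j\xi$, we get
$$|c_{w'}|\,e^{\langle w'a,x\rangle}\leq C\,|\Pi(\xi)|^k\,\|Y^w(s_j\xi)\|\leq Ce^{\langle s_jwa,x\rangle}\qquad(\xi\in\Omega).$$
If $c_{w'}\neq0$, this forces $w'a=s_jwa-t\alpha_j$ with $t\geq0$. Since $s_jw>w$, we have $\alpha_j(s_jwa)<0$. So $|w'a|=|a|$ is possible only for $t=0$, that is, for $w'=s_jw$. Finally, $M_j$ is invertible by (1).
\end{proof}

\begin{proposition}\label{Hvalued}
There is a continuous function $u=u_a=\sum_w\phi_w(a,\cdot)T_w$ from $\overline\TT$ to $\HH$, holomorphic on $\TT$ and near $\fa_+$, with the following properties.
\begin{enumerate}
\item[\rm(1)] $\varepsilon(u(\xi))=J(a,\xi)$.
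\item[\rm(2)] $\displaystyle|\phi_w(a,\xi)|\leq Ce^{\Re\langle wa,\xi\rangle}\prod_{\alpha\in R_+}(1+|\alpha(\xi)|)^{-k}$, where $C$ is locally bounded in $a$.
\item[\rm(3)] $u(g\xi)=q^{-\ell(g)}T_g\,u(\xi)$ for $\xi\in\ch$ and $g\in W$.
\item[\rm(4)] Let $\xi_0\in\ch$ have stabilizer $W_I$. Then $e_Iu(\xi_0)=u(\xi_0)$, and the restriction of $e_Iu$ to $\ch$ extends to a $W_I$-invariant real-analytic solution of $Lf=|a|^2f$ near $\xi_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a reduced expression $w=s_{j_1}\cdots s_{j_l}$ put $F^w=M_{j_1}\cdots M_{j_l}Y^1$. By Lemma \ref{monodromy}, this depends only on $w$ and is a non-zero multiple of $Y^w$. Furthermore,
$$M_jF^w=\begin{cases}F^{s_jw}&\text{if }s_jw>w,\\(1-q^{-1})F^w+q^{-1}F^{s_jw}&\text{if }s_jw<w.\end{cases}$$
Comparison with \eqref{Hecke} shows that $\mathbf F=\sum_wF^w\otimes T_w$ satisfies
\begin{equation}\label{MT}
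M_j\mathbf F=q^{-1}T_{s_j}\mathbf F,
\end{equation}
where $M_j$ acts on the first factor and $T_{s_j}$ on the second.

In particular, the non-zero solution $F=\sum_wq^{\ell(w)}F^w$ is fixed by all $M_j$. By Lemma \ref{monodromy}(3) it is holomorphic and $W$-equivariant near $0$, so its component at $g=1$ satisfies \eqref{Dunkl}. Thus $[F]=c'J(a,\cdot)$ with $c'\neq0$. We define $\phi_w=[F^w]/c'$, which gives (1). All normalizing factors are continuous in $a$.

For (2), let $\xi\in\TT'$ and $0<t\leq1$. Lemma \ref{Jost}, \eqref{scalar} and \eqref{rootbound} yield
$$|\phi_w(a,\xi_t)|+|\partial_\eta\phi_w(a,\xi_t)|\leq C\,t^{-2kN}e^{\Re\langle wa,\xi\rangle}\prod_{\alpha\in R_+}(1+|\alpha(\xi)|)^{-k}.$$
As $2kN<1$, the identity
$$\phi_w(a,\xi)=\phi_w(a,\xi_1)-i\int_0^1\partial_\eta\phi_w(a,\xi_t)\,dt$$
proves (2). It also extends $\phi_w(a,\cdot)$ continuously to $\overline\TT$.

Part (3) follows from \eqref{MT} and Lemma \ref{monodromy}(2). In the situation of (4), it gives $T_{s_j}u(\xi_0)=qu(\xi_0)$ for $j\in I$, and so $e_Iu(\xi_0)=u(\xi_0)$. By \eqref{MT}, $e_I\mathbf F$ is fixed by the $M_j$ with $j\in I$. The rest of (4) follows from Lemma \ref{monodromy}(3) and \eqref{scalar}.
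\end{proof}

\section{Positivity in the Kazhdan--Lusztig basis}

For $a\in\fa_+$ and $\xi\in\ch$ we define $Z_w(a,\xi)$ by
$$u_a(\xi)=\sum_{w\in W}Z_w(a,\xi)\,b_w .$$

\begin{theorem}\label{Zpositive}
We have $Z_w(a,\xi)\geq0$ for all $w\in W$. Moreover, $Z_{w_0}(a,0)>0$.
\end{theorem}

\begin{proof}
By Lemma \ref{gauge}, we have to show that the continuous function $d(\xi)=\nu(u(\xi))$ vanishes on $\ch$. We first bound its growth. Since $J(a,\xi)>0$ and $b_1=1$, we have $\nu(J(a,\xi)\cdot1)=0$. By Proposition \ref{Hvalued}(1),
$$u(\xi)-J(a,\xi)\cdot1=\sum_{w\neq1}\phi_w(a,\xi)\bigl(T_w-q^{\ell(w)}\bigr).$$
For $w\neq1$, the vector $wa$ does not belong to $\ch$. Hence there is $0<\gamma<|a|$ with $\langle wa,\xi\rangle\leq\gamma|\xi|$ for all $w\neq1$ and $\xi\in\ch$. Sublinearity and Proposition \ref{Hvalued}(2) give $d(\xi)\leq Ce^{\gamma|\xi|}$.

Choose $\gamma'$ with $\gamma<\gamma'<|a|$ and put $\psi(\xi)=\exp(\gamma'\sqrt{\rho^2+|\xi|^2})$. On radial functions, $L$ acts as the radial Laplacian in dimension $r+2kN$. For large $\rho$ we therefore have
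$$L\psi\leq\bigl(\gamma'^2+\gamma'(r+2kN)/\rho\bigr)\psi<|a|^2\psi .$$

Suppose that $d\not\equiv0$. Then $d/\psi$ attains a positive maximum $m$ at some point $\xi_0\in\ch$. Let $W_I$ be the stabilizer of $\xi_0$. Choose a real-linear functional $\lambda\leq\nu$ on $\HH$ with $\lambda(u(\xi_0))=d(\xi_0)$, and put $f=\lambda(e_Iu)$. By Lemma \ref{gauge},
$$f\leq\nu(e_Iu)\leq\nu(u)\leq m\psi\quad\text{on }\ch .$$
By Proposition \ref{Hvalued}(4), equality holds at $\xi_0$, and $f$ extends to a smooth $W_I$-invariant solution of $Lf=|a|^2f$ near $\xi_0$. So $g=f-m\psi$ is smooth and $W_I$-invariant near $\xi_0$, and it has a local maximum at $\xi_0$. Its gradient vanishes there, and consequently
$$Lg(\xi_0)=\Delta g(\xi_0)+2k\sum_{\alpha\in R_+:\,\alpha(\xi_0)=0}\frac{\partial_\alpha^2g(\xi_0)}{|\alpha|^2}\leq0 .$$
On the other hand, $Lg(\xi_0)=m\bigl(|a|^2\psi-L\psi\bigr)(\xi_0)>0$. This contradiction proves the first assertion.

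For the second, take $\xi_0=0$ and $I=\{1,\dots,r\}$. Then
$$u(0)=e_Iu(0)=\varepsilon(u(0))\,e_I=b_{w_0}/\varepsilon(b_{w_0}).\qedhere$$
\end{proof}

\section{Stable triples of flags}

In this section $v$ is an indeterminate. Let $\mathbf a=(a_1,a_2,a_3)\in\fa_+^3$. For $\bw=(w_1,w_2,w_3)\in W^3$ we put $\ell(\bw)=\sum_p\ell(w_p)$ and
$$\theta_j(\bw)=\langle w_1a_1+w_2a_2+w_3a_3,\varpi_j\rangle,\qquad D(\bw)=\{j:\theta_j(\bw)>0\}.$$
We call $\mathbf a$ \emph{generic} if no $\theta_j(\bw)$ vanishes, and we assume this from now on. For $g\in W$ let $D(g)=\{j:s_jg<g\}$.

Let $\mathcal B$ be the variety of Borel subgroups of $G$, and let $\delta(B,B')\in W$ denote the relative position. For $\mathbf B=(B_1,B_2,B_3)\in\mathcal B^3$ write $\delta(B,\mathbf B)=(\delta(B,B_p))_p\in W^3$. The triple $\mathbf B$ is called \emph{stable} if
$$\theta_j(\delta(B,\mathbf B))<0\qquad\text{for all }B\in\mathcal B\text{ and all }j.$$
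This notion depends only on the signs of the numbers $\theta_j(\bw)$, so $\mathbf a$ may be taken rational. By the Hilbert--Mumford criterion, it is then stability in the sense of geometric invariant theory for the polarization given by $\mathbf a$, and it coincides with semistability. Stable triples exist if and only if $\mathbf a\in\Gamma$. See \cite{BS00, KLM09, MFK94}.

Fix $B_0\in\mathcal B$. Let $X_\bw$ be the set of stable triples with $\delta(B_0,B_p)\leq w_p$ for $p=1,2,3$. It is open in a product of three Schubert varieties, and $B_0$ acts on it with finite stabilizers. The quotient
$$\mathcal M_\bw=X_\bw/B_0$$
is a projective variety. Indeed, it is a closed subvariety of the quotient of $\mathcal B^4$ by $G$, formed with the weights $\mathbf a$ on three factors and a sufficiently small regular weight on the fourth. If $\mathcal M_\bw$ is not empty, it is irreducible of dimension $d_\bw=\ell(\bw)-N-r$. We put
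$$\chi_\bw(v)=\sum_j\dim IH^j(\mathcal M_\bw)\,v^{\,j-d_\bw},$$
with $\chi_\bw=0$ if $\mathcal M_\bw$ is empty.

The following linear functional on the third tensor power of the Hecke algebra will come out of a contour deformation in Section 6. Write $T_\bw=T_{w_1}\otimes T_{w_2}\otimes T_{w_3}$, define $b_\bw$ likewise, and let $(h)_\bw$ be the coefficient of $T_\bw$ in $h$. Then
\begin{equation}\label{St}
\St(h):=\sum_{g\in W}(-1)^{|D(g)|}\,q^{-2\ell(g)}\sum_{\bw:\,D(\bw)=D(g)}q^{\ell(\bw)}\bigl(T_{(g,g,g)}\,h\bigr)_\bw .
\end{equation}

\begin{lemma}\label{count}
Let $q$ be a prime power, and consider the split form of $G$ over $\F_q$ with a rational Borel subgroup $B_0$. Then $\St(T_{\bw'})$ is the number of stable triples $\mathbf B\in\mathcal B(\F_q)^3$ with $\delta(B_0,\mathbf B)=\bw'$.
\end{lemma}

\begin{proof}
The Hecke algebra is the convolution algebra of $G(\F_q)$-invariant functions on $\mathcal B(\F_q)^2$, and $T_w$ is the indicator function of $\{\delta=w\}$. Let $\delta(B,B_0)=g$. Counting triples of Borel subgroups in two ways gives
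$$q^{\ell(w)}\,(T_gT_{w'})_w=q^{\ell(g)}\,\#\{B':\delta(B,B')=w,\ \delta(B_0,B')=w'\}.$$
There are $q^{\ell(g)}$ subgroups $B$ with $\delta(B,B_0)=g$. Hence $\St(T_{\bw'})$ is the sum, over all $\mathbf B$ with $\delta(B_0,\mathbf B)=\bw'$, of
$$n(\mathbf B)=\sum_{B}(-1)^{|D(\delta(B,B_0))|}\,\mathbf 1\bigl[D(\delta(B,B_0))=D(\delta(B,\mathbf B))\bigr].$$
We show that $n(\mathbf B)=1$ if $\mathbf B$ is stable, and $n(\mathbf B)=0$ otherwise.

Regard the elements $B\in\mathcal B(\F_q)$ as the chambers of the Tits building. The number $\theta_j(\delta(B,\mathbf B))$ depends only on the vertex of type $j$ of $B$. Call this vertex \emph{bad} if the number is positive. The term of $B$ in $n(\mathbf B)$ equals
$$\prod_{j=1}^r\Bigl(\mathbf 1\bigl[j\notin D(\delta(B,B_0))\bigr]-\mathbf 1\bigl[\text{the vertex of type $j$ of $B$ is bad}\bigr]\Bigr).$$
Expand the product. Each simplex with set of vertex types $S$ lies in exactly one chamber $B$ with $D(\delta(B,B_0))\subseteq S$, namely the one nearest to $B_0$. Therefore $n(\mathbf B)=1-\chi(\Sigma)$, where $\Sigma$ is the subcomplex of all simplices with only bad vertices, and $\chi(\Sigma)$ is its Euler characteristic.

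If $\mathbf B$ is stable, then $\Sigma$ is empty. Otherwise $\Sigma$ is not empty, because Kempf's destabilizing parabolic subgroup is defined over $\F_q$ \cite{Ke78}. The Euclidean cone over the building is a CAT(0) space which consists of one copy of $\ch$ for each chamber $B$. On this copy put
$$\theta(\xi)=\sum_p\langle\delta(B,B_p)a_p,\xi\rangle .$$
Each summand is a negative multiple of a Busemann function, so $\theta$ is concave, cf.\ \cite{KLM09}. The set $\{\theta>0\}$ is thus convex and hence contractible. As $\theta$ is linear on each chamber, shrinking the coordinates along the vertices which are not bad retracts this set onto $\Sigma\times(0,\infty)$. So $\chi(\Sigma)=1$.
\end{proof}

\begin{proposition}\label{IH}
We have $\St(b_\bw)=v^N(v-v^{-1})^r\chi_\bw(v)$. If $\mathcal M_\bw$ is not empty and $0<k<1/|R|$, then $\chi_\bw(e^{i\pi k})>0$.
\end{proposition}

\begin{proof}
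Choose a prime so large that $X_\bw$ and $\mathcal M_\bw$ have good reduction, with the same intersection Betti numbers and with stabilizers that are \'etale of order prime to the characteristic. Let $q$ run through the powers of this prime.

Normalize intersection complexes so that they start in degree $0$. By \cite{KL80}, the trace of Frobenius on the stalk of the intersection complex of $X_\bw$ at a triple in position $\bw'$ is $\prod_pP_{w'_p,w_p}(q)$. By Lemma \ref{count}, the sum of these traces over $X_\bw(\F_q)$ is $v^{\ell(\bw)}\St(b_\bw)$, which is a Laurent polynomial in $q$.

The complex descends to the Deligne--Mumford stack $[X_\bw/B_0]$, and its direct image on the coarse space $\mathcal M_\bw$ is the intersection complex of $\mathcal M_\bw$. Lang's theorem and the trace formula \cite{Be03} give
$$v^{\ell(\bw)}\St(b_\bw)=|B_0(\F_q)|\sum_j(-1)^j\operatorname{Tr}\bigl(\operatorname{Frob}_q,IH^j(\mathcal M_\bw)\bigr),$$
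where $|B_0(\F_q)|=q^N(q-1)^r$. Since $\mathcal M_\bw$ is projective, $IH^j$ is pure of weight $j$ \cite{BBD82}, so eigenvalues from different degrees cannot cancel. The left side is a Laurent polynomial in $q$, and hence all eigenvalues are integral powers of $q$. Thus $IH^j=0$ for odd $j$, and the last sum equals $v^{d_\bw}\chi_\bw(v)$. Inserting $d_\bw=\ell(\bw)-N-r$, we obtain the formula.

By the hard Lefschetz theorem \cite{BBD82}, $\chi_\bw$ is a non-empty sum of terms $(v^m-v^{-m})/(v-v^{-1})$ with
$$1\leq m\leq d_\bw+1\leq2N-r+1\leq|R|.$$
At $v=e^{i\pi k}$ such a term equals $\sin(\pi km)/\sin(\pi k)$, which is positive.
\end{proof}

\section{The integral of three Bessel functions}

We return to $v=e^{i\pi k}$. For $\mathbf a\in\fa_+^3$ and $\tau>0$ put
$$K_\tau(\mathbf a)=|W|\int_{\fa_+}\prod_{p=1}^3J(a_p,i\xi)\;e^{-\tau\sum_j\alpha_j(\xi)}\,\omega(\xi)d\xi .$$
The left side of \eqref{intro_formula} is to be understood as the limit of $K_\tau(\mathbf a)$ for $\tau\to0$.

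\begin{theorem}[Triple product formula]\label{formula}
Let $\mathbf a$ be generic. Then $K(\mathbf a)=\lim_{\tau\to0}K_\tau(\mathbf a)$ exists, and
\begin{equation}\label{Kformula}
K(\mathbf a)=|W|\,(2\sin\pi k)^r\sum_{\bw:\,\mathcal M_\bw\neq\emptyset}\chi_\bw(e^{i\pi k})\int_{\fa_+}\prod_{p=1}^3Z_{w_p}(a_p,\xi)\,\omega(\xi)d\xi .
\end{equation}
In particular, $K(\mathbf a)>0$ if $\mathbf a\in\Gamma$, and $K(\mathbf a)=0$ otherwise. Moreover,
\begin{equation}\label{Kbound}
|K_\tau(\mathbf a)|\leq C\sum_{\bw\in W^3}\prod_{j=1}^r|\theta_j(\bw)|^{k-1},
\end{equation}
where $C$ is independent of $\tau$ and locally bounded on $\fa_+^3$.
\end{theorem}

\begin{proof}
Put $\mathbf u=u_{a_1}\otimes u_{a_2}\otimes u_{a_3}=\sum_\bw\phi_\bw T_\bw$. By Proposition \ref{Hvalued}(1),
$$\prod_pJ(a_p,\xi)=\sum_\bw q^{\ell(\bw)}\phi_\bw(\xi)\qquad(\xi\in\overline\TT).$$
In the coordinates $\zeta_j=\alpha_j(\xi)$, the tube $\TT$ is a product of upper half-planes. The functions
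$$\Theta_\bw(\xi)=\phi_\bw(\xi)\,\Pi(\xi)^{2k}\,e^{i\tau\sum_j\zeta_j}$$
are holomorphic on $\TT$ and continuous on $\overline\TT$. For $\xi\in\fa_+$ we have $\Pi(i\xi)^{2k}=v^N\omega(\xi)$, and so
$$K_\tau(\mathbf a)=|W|\,v^{-N}\sum_\bw q^{\ell(\bw)}\int_{\fa_+}\Theta_\bw(i\xi)\,d\xi .$$
Since $t^{2k}(1+t)^{-3k}\leq\min(1,t^{-k})$ for $t>0$, Proposition \ref{Hvalued}(2) gives
\begin{equation}\label{Thetabound}
|\Theta_\bw(\xi)|\leq C\prod_{j=1}^r|\zeta_j|^{-k}\exp\bigl(\theta_j(\bw)\Re\zeta_j-\tau\Im\zeta_j\bigr).
\end{equation}

For each $\bw$ we rotate the contours, one variable at a time. The ray $\zeta_j\in i\R_+$ is turned to the negative real axis if $j\in D(\bw)$, and to the positive real axis otherwise. By \eqref{Thetabound}, the integrand decays exponentially in the quadrant which is swept out. Cauchy's theorem yields
$$\int_{\fa_+}\Theta_\bw(i\xi)\,d\xi=(-i)^r(-1)^{|D(\bw)|}\int_{O_\bw}\Theta_\bw(\xi)\,d\xi,$$
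where $O_\bw\subseteq\fa$ is the orthant on which $\alpha_j<0$ for $j\in D(\bw)$ and $\alpha_j>0$ for the other $j$. Integrating \eqref{Thetabound} over $O_\bw$ proves \eqref{Kbound}. It also allows us to pass to $\tau=0$ by dominated convergence.

Up to a null set, $O_\bw$ is the union of the chambers $g\fa_+$ with $D(g)=D(\bw)$. For $\xi\in\fa_+$ we have $\Pi(g\xi)^{2k}=q^{\ell(g)}\omega(\xi)$, and by Proposition \ref{Hvalued}(3),
$$\phi_\bw(g\xi)=q^{-3\ell(g)}\bigl(T_{(g,g,g)}\,\mathbf u(\xi)\bigr)_\bw .$$
Summing over $\bw$ and $g$, and comparing with \eqref{St}, we arrive at the absolutely convergent integral
$$K(\mathbf a)=|W|\,(-i)^rv^{-N}\int_{\fa_+}\St(\mathbf u(\xi))\,\omega(\xi)d\xi .$$
Now expand $\mathbf u(\xi)=\sum_\bw\prod_pZ_{w_p}(a_p,\xi)\,b_\bw$. By Proposition \ref{IH},
$$(-i)^rv^{-N}\St(b_\bw)=(2\sin\pi k)^r\chi_\bw(e^{i\pi k}).$$
All terms are non-negative by Theorem \ref{Zpositive} and Proposition \ref{IH}. They may therefore be integrated separately, and we obtain \eqref{Kformula}.

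If $\mathbf a\notin\Gamma$, there are no stable triples and the sum is empty. If $\mathbf a\in\Gamma$, it contains the term $\bw=(w_0,w_0,w_0)$. This term is positive, because its integrand is positive for $\xi\in\fa_+$ near $0$.
\end{proof}

\begin{remark}
For $R=A_1$ and $t=\langle a,\xi\rangle$, the functions $Z_1$ and $Z_{s_1}$ are positive multiples of $t^{1/2-k}I_{1/2-k}(t)$ and $t^{1/2-k}K_{1/2-k}(t)$, where $I$ and $K$ denote the modified Bessel functions. If $a_1,a_2,a_3$ are the side lengths of a triangle, the non-empty spaces $\mathcal M_\bw$ are a projective line and three points, so the coefficients $\chi_\bw$ are $2\cos\pi k,1,1,1$. In general, a space $\mathcal M_\bw\cong\mathbb P^{m-1}$ contributes $\sin(\pi km)/\sin(\pi k)$, which changes sign at $k=1/m$. This is what restricts the method to small $k$.
\end{remark}

\section{The product formula and Macdonald's Laplace transform}

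\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: regular points.} Let $x,y\in\fa_+$ and $f\in C_c^\infty(\fa_+)$. Insert the damping factor from the definition of $K_\tau$ into \eqref{mu} and apply Fubini's theorem. For $\mathbf a=(x,y,\bar z)$ and fixed $\bw$, the numbers $\theta_j(\bw)$ are affine coordinates of $z$. So $\mathbf a$ is generic for almost all $z$, and the bound \eqref{Kbound} is locally integrable in $z$. Letting $\tau\to0$, we get
\begin{equation}\label{density}
\mu_{x,y}(f)=|W|\,c^{-2}\int_{\fa_+}f(z)\,K(x,y,\bar z)\,\omega(z)dz .
\end{equation}
By Theorem \ref{formula}, this is non-negative if $f\geq0$, and it vanishes if $\supp f$ does not meet $H(x,y)$.

\smallskip
\emph{Step 2: the walls.} Let $f\in C_c^\infty(\fa)$ be invariant. Multiplying $f$ by cutoff functions with values in $[0,1]$, we obtain $f_m\in C_c^\infty(\fa_+)$ with $f_m\to f$ in $L^2(\omega)$. Let $x\in\fa_+$ and $0\leq g\in C_c^\infty(\fa_+)$. By \eqref{mu} and the Plancherel theorem,
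$$\Bigl|\int_\fa g(y)\,\mu_{x,y}(f-f_m)\,\omega(y)dy\Bigr|\leq\|g\|_{L^2(\omega)}\|f-f_m\|_{L^2(\omega)}\longrightarrow0 .$$
Hence $\int g(y)\mu_{x,y}(f)\omega(y)dy$ is non-negative if $f\geq0$, and it is zero if $\supp f$ misses $H(x,y)$ for all $y\in\supp g$. Both $\mu_{x,y}(f)$ and $H(x,y)$ are continuous in $(x,y)$. It follows that, for all $x,y\in\ch$, the distribution $\mu_{x,y}$ is a positive measure supported in the compact set $H(x,y)$.

Inserting the inversion formula for $f$ into the left side of \eqref{mu} gives \eqref{product} for $\xi\in i\fa$, and then for all $\xi$ by analyticity. At $\xi=0$ we see that $\mu_{x,y}$ has mass one. Uniqueness follows from the inversion formula as well. The convolution $\delta_x*\delta_y=\mu_{x,y}$ is weakly continuous and extends to bounded measures. It is commutative and associative with unit $\delta_0$, since the Dunkl transform is injective and turns it into a pointwise product.

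\smallskip
\emph{Step 3: the support.} Let $\epsilon>0$. Choose a probability measure $\gamma$ on $\ch$, supported in $\{|z|\leq\epsilon\}$, whose density with respect to $\omega$ is a smooth invariant function $g$ with $\widehat g\geq0$. The convolution square of a suitable radial bump function has these properties. The density of $\delta_x*\gamma$ is
$$z\longmapsto c^{-2}\int_\fa\widehat g(\xi)\,J(x,-i\xi)J(z,i\xi)\,\omega(\xi)d\xi .$$
It is continuous, and it is positive at $z=x$. So $\supp(\delta_x*\gamma)$ contains a neighborhood of $x$ in $\ch$, and the same holds for $y$.

Let $z\in H(x,y)$. As $\Gamma$ is convex with non-empty interior, it contains a generic triple $(x',y',\bar z')$ with $x'$ and $y'$ in these neighborhoods and $|z-z'|<\epsilon$. By Theorem \ref{formula}, $K$ is positive near this triple, and so $z'\in\supp\mu_{x',y'}$ by \eqref{density}. Positivity and continuity of the convolution give
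$$z'\in\supp\bigl((\delta_x*\gamma)*(\delta_y*\gamma)\bigr)=\supp(\mu_{x,y}*\gamma*\gamma).$$
By Step 2, this set lies within distance $2\epsilon$ of $\supp\mu_{x,y}$. Since $\epsilon$ was arbitrary, we conclude that $\supp\mu_{x,y}=H(x,y)$.

\smallskip
\emph{Step 4: the hypergroup.} By Step 3, $\supp\mu_{x,y}$ depends continuously on $(x,y)$, and it contains $0$ exactly when $y=\bar x$. The involution $x\mapsto\bar x$ respects the convolution, because $J(\bar x,\xi)=J(x,-\xi)$. With Step 2, this establishes the axioms of a commutative hypergroup \cite{Je75}. Finally, for an invariant $f\in C_c^\infty(\fa)$, the function $y\mapsto\mu_{x,y}(f)$ is continuous and compactly supported, with Dunkl transform $\widehat f(\xi)J(x,i\xi)$. Evaluation at $\xi=0$ shows that $\omega(y)dy$ is translation invariant.
\end{proof}

The inclusion of the support in the Horn polytope survives analytic continuation in $k$.

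\begin{corollary}\label{support}
Let $R$ be crystallographic. For every constant multiplicity $k>0$ and all $x,y\in\ch$, the distribution $\mu_{x,y}$ defined by \eqref{mu} is supported in $H(x,y)$.
\end{corollary}

\begin{proof}
Let $f\in C_c^\infty(\fa)$ be invariant with support disjoint from $H(x,y)$. For $\Re k>0$ and $x,\xi\in\fa$, the function $J_k(x,i\xi)$ is holomorphic in $k$ and bounded by $|W|^{1/2}$, see \cite{O93, dJ93}. The transform of $(-L)^mf$ is $|\xi|^{2m}\widehat f$, and $L^mf$ depends polynomially on $k$. Hence $\widehat f$ decays rapidly, locally uniformly in $k$, and the integral in \eqref{mu} is holomorphic on $\{\Re k>0\}$. By Theorem \ref{main} it vanishes for $0<k<1/|R|$, and therefore it vanishes identically.
\end{proof}

We end with the question from which we started. Let $R=A_{n-1}$ act on $\R^n$. A shift of $x$ by $s(1,\dots,1)$ multiplies $J(x,\xi)$ by $e^{s(\xi_1+\dots+\xi_n)}$. So Theorem \ref{main} extends to $\R^n$, where $H(x,y)$ is the set of spectra of sums of Hermitian matrices with spectra $x$ and $y$. Macdonald's Laplace transform of a measure $m$ on the cone $\{x_1\geq\dots\geq x_n\geq0\}$ is
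$$\mathcal Lm(z)=\int J(x,-z)\,dm(x).$$

\begin{corollary}
Let $0<k<1/(n(n-1))$. Let $m_1,m_2$ be positive measures on this cone whose Laplace transforms are finite on $(0,\infty)^n$. Then $m_1*m_2$ is a positive measure on the same cone, and
$$\mathcal L(m_1*m_2)(z)=\mathcal Lm_1(z)\,\mathcal Lm_2(z)\qquad(\Re z\in(0,\infty)^n).$$
\end{corollary}

\begin{proof}
A sum of positive semidefinite matrices is positive semidefinite, so $H(x,y)$ lies in the cone whenever $x$ and $y$ do. For real $z$ the identity follows from \eqref{product} and Tonelli's theorem. It extends to complex $z$ by Fubini's theorem, since $|J(x,-z)|\leq J(x,-\Re z)$, see \cite{R20}.
\end{proof}

\end{document}
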